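\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\begin{document}

\title{Generalized Gibbs ensembles for KdV in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polynomial conservation laws of even order for the KdV equation are coercive, although their densities are not bounded below. This allows us to construct the corresponding generalized Gibbs ensembles on the real line, with no cutoff. We show that almost every sample generates a unique global solution and that the ensembles are invariant.

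In this way, we obtain exponentially mixing equilibria for KdV whose samples have any desired number of derivatives. The ensembles of odd order cannot be normalized, even on a circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Korteweg--de Vries equation
\begin{equation}\label{kdv}\tag{KdV}
\partial_t q=-\partial_x^3q+6q\,\partial_xq
\end{equation}
governs a real-valued wave profile $q(t,x)$. The variable $x$ will range over a circle $\T_\ell:=\R/\ell\Z$ or over the line, which we regard as the case $\ell=\infty$.

Our subject is the statistical equilibrium of this equation on the line. Equilibria are built from conserved quantities, and \eqref{kdv} has an infinite sequence of them. It begins
\begin{gather*}
E_{-1}=\int\tfrac12q\,dx,\qquad E_0=\int\tfrac12q^2\,dx,\qquad E_1=\int\tfrac12(q')^2+q^3\,dx,\\
E_2=\int\tfrac12(q'')^2+5q(q')^2+\tfrac52q^4\,dx,
\end{gather*}
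and in general $E_j$ has leading term $\frac12\int(q^{(j)})^2$. Given $\beta_n>0$ and real numbers $\beta_{-1},\ldots,\beta_{n-1}$, the \emph{generalized Gibbs ensemble of order $n$} is the formal measure
\begin{equation}\label{GGE}
\tfrac1Z\exp\{-G(q)\}\,dq\qtq{with}G:=\sum_{j=-1}^n\beta_jE_j .
\end{equation}

Such ensembles are the starting point of generalized hydrodynamics; see \cite{Spohn}. Their analogues for the infinite Toda lattice are well understood \cite{GM,KXZ}. For \eqref{kdv} on the line, to our knowledge, only the case $n=0$ has been constructed. This is white noise. Its invariance was proved on the circle by Quastel and Valk\'o \cite{QV} and on the line by Killip, Murphy, and Vi\c{s}an \cite{KMV}. We determine what happens at all other orders:

\begin{theorem}\label{T:1.1}
Let $n\geq2$ be even. For all values of the parameters, the ensemble \eqref{GGE} exists on the line, as the limit of periodic ensembles without cutoff. It is translation invariant and exponentially mixing in space. Almost every sample is the initial datum of a global solution of \eqref{kdv}, unique among tempered solutions, and the resulting flow preserves the ensemble.

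If $n\geq1$ is odd, then \eqref{GGE} cannot be normalized on any circle.
\end{theorem}

Precise statements are given in Propositions~\ref{P:Gibbs} and~\ref{P:odd} and in Theorem~\ref{T:flow}. There we also show that the solutions are limits of periodic ones and that they are locally $C^s$ in space for every $s<n-\frac12$. In particular, they are classical solutions when $n\geq4$.

On a fixed circle, invariant measures of the form \eqref{GGE} have a long history. Bourgain \cite{B94} treated $n=1$, and Zhidkov \cite{Zh} treated higher orders; see \cite{LPSV,TV} for related equations. Following Lebowitz, Rose, and Speer \cite{LRS}, one obtains a finite measure in this setting by restricting to a set on which lower-order conserved quantities are bounded. Such a constraint is not local, and it behaves badly as the period grows. This has been studied in detail for the focusing Schr\"odinger equation in \cite{Rider,TW}.

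Far fewer invariant measures are known on the line. Besides white noise, there is the family found by Forlano, Killip, and Vi\c{s}an \cite{FKV}, who applied the Miura map to the Gibbs states of the defocusing modified KdV equation. These samples are as rough as white noise; in particular, they are not functions. Smooth invariant measures arise from isospectral tori of almost periodic solutions (see, e.g., \cite{BDGL}), but these are not mixing.

The main difficulty in proving Theorem~\ref{T:1.1} is to see why the measure should exist at all. The density of $E_2$ is not bounded below. Integration by parts does not help: it gives
\[
2E_2=\int(q'')^2-5q^2q''+5q^4\,dx,
\]
and the integrand is an indefinite quadratic form in $q''$ and $q^2$. Indeed, a lack of coercivity is named in \cite{FKV} as an obstruction to Gibbs states for \eqref{kdv} beyond $E_0$. Our second result shows that this obstruction is confined to odd orders.

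\begin{theorem}\label{T:1.2}
For each even $n\geq2$ there is a constant $c>0$ so that
\[
E_n(q)\geq c\int_\R|q^{(n)}|^2+|q|^{n+2}\,dx\qtq{for all}q\in H^n(\R).
\]
\end{theorem}

That $E_n\geq0$ for even $n$ can be read off from the classical trace formulae of Zakharov and Faddeev \cite{ZF}. It is also classical that $E_n$ controls $\|q^{(n)}\|_{L^2}^2$ up to a superlinear function of $\|q\|_{L^2}$. Neither fact suffices here. We need a positive constant $c$ to absorb the thermal fluctuations, and we need a bound that is additive over distant regions of space.

\subsection{Overview of the paper}
Section~\ref{S:2} proves Theorem~\ref{T:1.2}. Scattering theory provides two inequalities, one effective for an isolated peak and the other for a long wave train of uniform size. The remaining issue is that a general $q$ may involve many amplitudes at once. We resolve it by passing to the minimizer of an obstacle problem.

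In Section~\ref{S:3}, we construct the ensembles by a transfer operator. This approach was used for first-order energies in \cite{FKV,MV}, and like \cite{FKV} we use the spectral gap to compare finite and infinite volume. In our setting, there is no confining potential to make the operator compact. We recover compactness by conjugating with a storage function in the sense of control theory \cite{Willems}; its existence is precisely what Theorem~\ref{T:1.2} provides.

Section~\ref{S:4} shows that the ensembles are stationary solutions of the Liouville equation. Section~\ref{S:5} converts this into a flow. Existence comes from the superposition principle, as in \cite{AFS}. For uniqueness, we use stationarity to bound the growth of solutions at infinity and then apply Gronwall's inequality. This strategy was used by Bourgain \cite{B00} and subsequently in \cite{BS,FKV}.

\subsection*{Notations}
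All functions are real-valued unless they arise from scattering theory or Fourier series. Implicit constants may depend on $n$ and on the $\beta_j$. We write
\[
Jq(x):=\bigl(q(x),q'(x),\ldots,q^{(n-1)}(x)\bigr)\in\R^n .
\]
For a compact interval $I$ and non-integer $s$, $C^s(I)$ is the usual H\"older space. The spaces $C^k(\R)$ carry the topology of locally uniform convergence, and periodic functions are viewed as functions on $\R$.

\section{Coercivity of the conservation laws}\label{S:2}

We first recall the structure of $E_j$; see \cite{KMGZ}. Assign to $q^{(\alpha)}$ the \emph{weight} $\alpha+2$, and add weights under multiplication. For $j\geq0$,
\[
E_j(q)=\int e_j(q)\,dx\qtq{with}e_j(q)=\tfrac12(q^{(j)})^2+P_j(q),
\]
where $P_j$ is a linear combination of monomials in $q,\ldots,q^{(j-1)}$. Each monomial has weight $2j+4$ and at least three factors, and so contains at most $2j-2$ derivatives in total. We also set $e_{-1}(q)=\frac12q$. The scaling
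\begin{equation}\label{scaling}
q(x)\mapsto\lambda^2q(\lambda x)
\end{equation}
multiplies $E_j$ by $\lambda^{2j+3}$.

Having fixed $n$, we define
\[
\nu(q):=\sum_{\alpha=0}^n|q^{(\alpha)}|^{\frac{2n+4}{\alpha+2}} .
\]
A monomial of weight $w$ is bounded pointwise by $\nu(q)^{w/(2n+4)}$. For $\alpha<n$, the Gagliardo--Nirenberg and Young inequalities give
\begin{equation}\label{GN}
\int_\R|q^{(\alpha)}|^{\frac{2n+4}{\alpha+2}}\,dx\leq\eps\int_\R|q^{(n)}|^2\,dx+C_\eps\int_\R|q|^{n+2}\,dx .
\end{equation}
Consequently,
\begin{equation}\label{Garding}
\int_\R\nu(q)\,dx\leq C\Bigl[E_n(q)+C\int_\R|q|^{n+2}\,dx\Bigr].
\end{equation}
Our goal in this section is the following equivalent form of Theorem~\ref{T:1.2}.

\begin{theorem}[Coercivity]\label{T:coercive}
For each even $n\geq2$ there is a $c_n>0$ so that
\[
E_n(q)\geq c_n\int_\R\nu(q)\,dx\qtq{for all}q\in H^n(\R).
\]
\end{theorem}

For $q\in C_c^\infty(\R)$, let $-\kappa_1^2<-\kappa_2^2<\cdots$ be the eigenvalues of $-\partial^2+q$, with $\kappa_m>0$. Let $T(k)$ and $R(k)$ be its transmission and reflection coefficients, and set $\tau(k):=-\log|T(k)|\geq0$. The Zakharov--Faddeev trace formulae \cite{ZF} state that
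\begin{equation}\label{ZF}
2^{-2j-3}E_j(q)=\frac1\pi\int_0^\infty k^{2j+2}\tau(k)\,dk+\frac{(-1)^j}{2j+3}\sum_m\kappa_m^{2j+3}\qtq{for}j\geq-1 .
\end{equation}
When $j$ is even, both terms are non-negative. This has the following consequences.

\begin{lemma}\label{L:AB}
Let $n\geq2$ be even. For all compactly supported $q\in H^n(\R)$ and all $\eps>0$,
\begin{align}
\|q\|_{L^\infty}^{n+\frac32}&\lesssim E_n(q),\label{A}\\
\|q\|_{L^2}^2&\lesssim\eps^{-n}E_n(q)+\eps\|q\|_{L^1}.\label{B}
\end{align}
\end{lemma}

\begin{proof}
By density, we may assume $q\in C_c^\infty(\R)$.

We begin with \eqref{B}. The Lieb--Thirring inequality $\sum\kappa_m\leq\frac12\|q\|_{L^1}$ of \cite{HLT} and the case $j=-1$ of \eqref{ZF} show that
\[
\int_0^\infty\tau(k)\,dk+\sum_m\kappa_m\lesssim\|q\|_{L^1}.
\]
Now use the inequality $k^2\leq\eps+\eps^{-n}k^{2n+2}$ in both terms of the case $j=0$ of \eqref{ZF}.

For \eqref{A}, we use the pointwise trace formula of \cite{GHS}; cf.\ \cite{DT}. We recall the short derivation. Fix $x$, and let $g(z)$ be the value at $(x,x)$ of the kernel of $(-\partial^2+q-z)^{-1}$. This is a Herglotz function. Put $\xi(\lambda):=\frac1\pi\arg g(\lambda+i0)\in[0,1]$, which vanishes below the spectrum. If $f_+$ is the Jost solution normalized at $+\infty$, then for $k>0$,
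\[
g(k^2+i0)=\tfrac i{2k}f_+(x,k)\bigl[\,\overline{f_+(x,k)}+R(k)f_+(x,k)\bigr].
\]
As $|\arg(1+\zeta)|\leq\frac\pi2|\zeta|$ for $|\zeta|<1$, it follows that $|\xi(k^2)-\frac12|\leq\frac12|R(k)|$.

Let $\xi_0:=\frac12\mathbf 1_{(0,\infty)}$. Since $R$ decays rapidly, $\xi-\xi_0$ is integrable. The exponential representation of Herglotz functions and the asymptotic
\[
2\kappa g(-\kappa^2)=1-\tfrac{q(x)}{2\kappa^2}+o(\kappa^{-2})\qtq{as}\kappa\to\infty
\]
then yield
\[
\log\bigl[2\kappa g(-\kappa^2)\bigr]=\int\frac{\xi(\lambda)-\xi_0(\lambda)}{\lambda+\kappa^2}\,d\lambda
\qtq{and so}q(x)=-2\int(\xi-\xi_0)\,d\lambda .
\]
Therefore
\[
|q(x)|\leq2\kappa_1^2+2\int_0^\infty k|R(k)|\,dk,
\]
with $\kappa_1=0$ if there are no eigenvalues. Now $|R|^2=1-e^{-2\tau}\leq\min\{1,2\tau\}$. Splitting the integral at $k=r$ and using Cauchy--Schwarz and \eqref{ZF}, we obtain
\[
|q(x)|\lesssim E_n^{\frac2{2n+3}}+r^2+E_n^{\frac12}r^{\frac12-n}.
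\]
Optimizing in $r$ proves \eqref{A}.
\end{proof}

To control the cost of cutting a function in two, we will use the following estimate. If $I$ has unit length and $\|f\|_{L^\infty(I)}\leq1$, then
\begin{equation}\label{cell}
\int_I|e_n(f)|+|f|^{n+2}\,dx\lesssim\|f\|_{H^n(I)}^2 .
\end{equation}
Indeed, $\|f^{(\alpha)}\|_{L^{2n/\alpha}(I)}\lesssim\|f\|_{H^n(I)}^{\alpha/n}\|f\|_{L^\infty(I)}^{1-\alpha/n}$. So a monomial with at least two factors and $m\leq2n$ derivatives contributes at most a multiple of $\|f\|_{H^n(I)}^{m/n}\|f\|_{L^\infty(I)}^{2-m/n}$, and \eqref{cell} follows from Sobolev embedding.

\begin{proof}[Proof of Theorem~\ref{T:coercive}]
Given $0<\delta\leq1$, let
\[
F(f):=E_n(f)-\delta\int_\R|f|^{n+2}\,dx .
\]
In view of \eqref{Garding}, it suffices to show that $F\geq0$ on $C_c^\infty(\R)$ when $\delta$ is small enough. Suppose that $F$ takes a negative value. We will derive a lower bound on $\delta$. All constants in this proof depend only on $n$.

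By \eqref{scaling}, $F$ takes a negative value on the set of $f\in H^n(\R)$ that satisfy $\|f\|_{L^\infty}\leq1$ and are supported in a certain compact interval centered at the origin. By \eqref{Garding}, minimizing sequences in this set are bounded in $H^n$, and so they are precompact in $C^{n-1}$. Thus the minimum is attained at some $f$. We must have $\|f\|_{L^\infty}=1$, for otherwise applying \eqref{scaling} with $\lambda$ slightly larger than one would lower $F$. Translating both $f$ and the interval, we arrange that $|f(0)|=1$.

For each integer $b\geq1$, let
\[
V_b:=\|f\|_{H^n(-b,b)}^2\qtq{and}v_b:=V_{b+1}-V_b .
\]
Choose cutoffs $0\leq\chi_b\leq1$ that equal one on $[-b,b]$, vanish outside $[-b-1,b+1]$, and have derivatives bounded uniformly in $b$. By \eqref{cell},
\[
\bigl|F(f)-F(\chi_bf)-F((1-\chi_b)f)\bigr|\lesssim v_b .
\]
As $(1-\chi_b)f$ is a competitor in the minimization, $F(\chi_bf)\leq Cv_b$. Hence
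\begin{equation}\label{cut}
E_n(\chi_bf)\lesssim v_b+\delta b .
\end{equation}

We draw three conclusions from \eqref{cut}. First, since $|f(0)|=1$, \eqref{A} provides a constant $c_0>0$ so that
\begin{equation}\label{c1}
v_b+\delta b\geq c_0\qtq{for all}b\geq1 .
\end{equation}
Second, \eqref{Garding} and $|f|\leq1$ give $V_b\lesssim E_n(\chi_bf)+\|\chi_bf\|_{L^2}^2$. Combining this with \eqref{B}, we find that for $0<\eps\leq1$,
\begin{equation}\label{c2}
V_b\leq C_1\eps^{-n}(v_b+\delta b)+C_1\eps b .
\end{equation}
Third, taking $\eps=1$ in \eqref{c2} gives $V_b\leq\theta V_{b+1}+2b$ with $\theta=C_1/(1+C_1)<1$. As $\sup_bV_b<\infty$, we may iterate this to obtain
\begin{equation}\label{c3}
V_b\leq C_2b\qtq{for all}b\geq1 .
\end{equation}

Now let $B\geq2$ be an integer and suppose $\delta\leq c_0/(2B)$. By \eqref{c1}, we have $V_B\geq\frac12c_0(B-1)$. By \eqref{c3}, there is a $b\in[B,2B)$ with $v_b\leq2C_2$. Using this $b$ in \eqref{c2} yields
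\[
\tfrac12c_0(B-1)\leq C_1\eps^{-n}(2C_2+c_0)+2C_1\eps B .
\]
This is false if we first take $\eps$ small and then $B$ large. For this value of $B$, which depends only on $n$, we conclude that $\delta>c_0/(2B)$.
\end{proof}

\section{Generalized Gibbs measures}\label{S:3}

Using \eqref{scaling} to choose the unit of length, we assume from now on that $\beta_n=1$. Then
\[
G(q)=\int\tfrac12(q^{(n)})^2+P(q)\,dx\qtq{with}P:=P_n+\sum_{j<n}\beta_je_j .
\]
Note that $P(q)$ is a polynomial in $Jq$. For any $n\geq1$ and $\eps>0$, we have the pointwise bound
\begin{equation}\label{pert}
|P(f+y)-P_n(f)|\leq\eps\,\nu(f)+C_\eps(1+|Jy|)^{n+2}.
\end{equation}
To see this, expand the difference. Each term is the product of a monomial in $f$ of some weight $w<2n+4$ and a monomial in $y$ with at most $\frac12(2n+4-w)$ factors. So \eqref{pert} follows from Young's inequality.

On the circle, the meaning of \eqref{GGE} is standard. Let $\gamma_\ell$ be the $\sigma$-finite measure under which the mean of $q$ is distributed according to Lebesgue measure and, independently, the mean-zero part of $q$ is centered Gaussian with covariance $(-\partial^2)^{-n}$. Its samples are $C^s$ for all $s<n-\frac12$. We define
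\begin{equation}\label{muell}
d\mu_\ell:=\tfrac1{Z_\ell}e^{-\int_{\T_\ell}P(q)\,dx}\,d\gamma_\ell\qtq{with}Z_\ell:=\int e^{-\int_{\T_\ell}P(q)\,dx}\,d\gamma_\ell ,
\end{equation}
provided $Z_\ell<\infty$. Except in Proposition~\ref{P:odd}, $n\geq2$ will be even and $\ell$ will belong to $\{3,4,5,\ldots\}\cup\{\infty\}$.

\begin{proposition}[Generalized Gibbs measure]\label{P:Gibbs}
We have $Z_\ell<\infty$ for finite $\ell$. There is a translation-invariant probability measure $\mu_\infty$ on $C^{n-1}(\R)$ and a constant $\theta>0$ with the following properties:\\
\textup{(i)} For integers $1\leq m\leq\ell-2$, the laws of $q|_{[0,m]}$ under $\mu_\ell$ and under $\mu_\infty$ differ by $O(e^{-\theta(\ell-m)})$ in total variation.\\
\textup{(ii)} For each $n-1<s<n-\frac12$, there is an $\eta>0$ so that
\[
\sup_{\ell\leq\infty}\int\exp\bigl\{\eta\|q\|_{C^s([0,1])}^2\bigr\}\,d\mu_\ell<\infty .
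\]
In particular, for $R\geq2$ and $1\leq r<\infty$, and uniformly in $\ell$,
\begin{equation}\label{log}
\int\|q\|_{C^s([-R,R])}^r\,d\mu_\ell\lesssim_{r,s}\log^{r/2}R .
\end{equation}
\textup{(iii)} If $F_1$ and $F_2$ are bounded by one and depend only on $q|_{(-\infty,0]}$ and $q|_{[m,\infty)}$, respectively, then their covariance under $\mu_\infty$ is $O(e^{-\theta m})$.
\end{proposition}

\subsection{The transfer operator}
We prepare for the proof with three lemmas. The first localizes Theorem~\ref{T:coercive}, at the price of a boundary term.

\begin{lemma}[Storage function]\label{L:storage}
There is a Borel function $S:\R^n\to\R$ so that for all $f\in H^n(0,1)$,
\[
\int_0^1e_n(f)\,dx\geq c_n\int_0^1\nu(f)\,dx+S\bigl(Jf(1)\bigr)-S\bigl(Jf(0)\bigr).
\]
\end{lemma}

\begin{proof}
Let
\[
S(a):=\inf\int_{-\infty}^0e_n(f)-c_n\nu(f)\,dx,
\]
where the infimum is over $f\in H^n(-\infty,0)$ of bounded support with $Jf(0)=a$. All such $f$ can be continued to $(0,\infty)$ by one and the same compactly supported function. Thus Theorem~\ref{T:coercive} gives $S(a)>-\infty$.

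Fix smooth compactly supported functions $\zeta_\alpha$ so that the vectors $J\zeta_\alpha(0)$ form the standard basis of $\R^n$. Writing $f=f_0+\sum a_\alpha\zeta_\alpha$ with $Jf_0(0)=0$ exhibits $S$ as an infimum of continuous functions of $a$, so $S$ is Borel. The stated inequality follows by concatenation.
\end{proof}

The second lemma converts deterministic bounds into bounds on Gaussian integrals. It is a well-known dual form of Talagrand's inequality; a closely related variational principle is used to bound partition functions in \cite{BG}.

\begin{lemma}\label{L:T2}
Let $\gamma$ be a centered Gaussian measure on a separable Banach space, with Cameron--Martin space $H$. Suppose $U$ and $V\geq0$ are Borel functions with $U(y+h)\leq\frac12\|h\|_H^2+V(y)$ for all $y$ and all $h\in H$. Then
\[
\log\int e^U\,d\gamma\leq\int V\,d\gamma .
\]
\end{lemma}

\begin{proof}
By monotone convergence, we may assume that $U$ is bounded above. Let $Z=\int e^Ud\gamma$ and $d\tilde\gamma=Z^{-1}e^Ud\gamma$. Talagrand's inequality \cite{FU,Tal} provides a random pair $(y,h)$ so that $y$ has law $\gamma$, $y+h$ has law $\tilde\gamma$, and $\frac12\E\|h\|_H^2$ is at most the entropy of $\tilde\gamma$ relative to $\gamma$. This entropy equals $\E\,U(y+h)-\log Z$. Hence $\log Z\leq\E\,V(y)$.
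\end{proof}

Given $a,b\in\R^n$, let $h_{ab}$ be the polynomial of degree at most $2n-1$ with $Jh_{ab}(0)=a$ and $Jh_{ab}(1)=b$. It is orthogonal to $H^n_0(0,1)$ for the form $\int_0^1(f^{(n)})^2$. Let $\gamma_0$ be the Gaussian measure whose Cameron--Martin space is $H_0^n(0,1)$ with this form. This is the law of $(n-1)$-fold integrated Brownian motion conditioned on $Jy(0)=Jy(1)=0$. It is supported on the closure of $H^n_0(0,1)$ in $C^s([0,1])$ for each $s<n-\frac12$.

We define a measure $\rho_{ab}$ on paths as the image under $y\mapsto h_{ab}+y$ of
\[
\exp\Bigl\{S(b)-S(a)-\int_0^1\tfrac12(h_{ab}^{(n)})^2+P(h_{ab}+y)\,dx\Bigr\}\,d\gamma_0(y).
\]
Its total mass will be denoted $K(a,b)$.

\begin{lemma}\label{L:kernel}
For $n-1<s<n-\frac12$, there is an $\eta>0$ so that
\begin{equation}\label{rho}
\sup_{a,b}\int\exp\bigl\{\eta\|q\|_{C^s([0,1])}^2\bigr\}\,d\rho_{ab}(q)<\infty .
\end{equation}
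In particular, there is an $\eta'>0$ so that
\begin{equation}\label{Kbound}
0<K(a,b)\lesssim\omega(a)\omega(b)\qtq{with}\omega(a):=e^{-\eta'|a|^2}.
\end{equation}
\end{lemma}

\begin{proof}
The integral in \eqref{rho} has the form $\int e^Ud\gamma_0$. Given $h\in H^n_0(0,1)$, set $f=h_{ab}+h$. Using orthogonality, then \eqref{pert} with $\eps=c_n/2$, and then Lemma~\ref{L:storage}, we get
\begin{align*}
U(y+h)-\tfrac12\|h\|_H^2&=S(b)-S(a)-\int_0^1\tfrac12(f^{(n)})^2+P(f+y)\,dx+\eta\|f+y\|_{C^s}^2\\
&\leq-\tfrac{c_n}2\int_0^1\nu(f)\,dx+2\eta\|f\|_{C^s}^2+C(1+\|y\|_{C^s})^{n+2}.
\end{align*}
Every exponent in the definition of $\nu$ is at least two, so
\[
\|f\|_{C^s}^2\lesssim\|f\|_{H^n}^2\lesssim1+\int_0^1\nu(f)\,dx .
\]
Thus for small $\eta$, Lemma~\ref{L:T2} applies with $V(y)=C(1+\|y\|_{C^s})^{n+2}$, which is integrable and independent of $a$ and $b$. This proves \eqref{rho}. As $|a|+|b|\lesssim\|q\|_{C^s}$ holds $\rho_{ab}$-almost everywhere, \eqref{Kbound} follows.
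\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Gibbs}]
The space $H^n(\T_\ell)$ is the direct sum of the spaces $H^n_0(i,i+1)$ and of the finite-dimensional space of $C^{n-1}$ splines of degree at most $2n-1$ with integer knots. This sum is orthogonal for $\int(q^{(n)})^2$, and the splines are parametrized by the vectors $a_i:=Jq(i)$. Decomposing $\gamma_\ell$ accordingly, we see that $e^{-\int P}d\gamma_\ell$ is a constant multiple of
\[
\prod_{i\in\Z/\ell\Z}d\rho_{a_ia_{i+1}}\bigl(q|_{[i,i+1]}\bigr)\,da_i .
\]
Here the factors involving $S$ cancel around the circle. By \eqref{Kbound}, the total mass $\int K^\ell(a,a)\,da$ is finite, where $K^m$ denotes the iterated kernel. Thus $Z_\ell<\infty$.

The kernel $K$ is strictly positive and Hilbert--Schmidt on $L^2(\R^n)$. By Jentzsch's theorem \cite[Theorem~V.6.6]{Schaefer}, its spectral radius $\lambda$ is positive and is an algebraically simple eigenvalue, and the rest of the spectrum lies in a strictly smaller disk. The right and left eigenfunctions $\psi$ and $\psi^*$ are positive. We normalize them so that $\int\psi\psi^*=1$, and note that \eqref{Kbound} gives $\psi+\psi^*\lesssim\omega$. Applying the spectral gap to the middle factor in $K^m=KK^{m-2}K$, and \eqref{Kbound} to the outer two, we obtain
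\begin{equation}\label{gap}
\bigl|\lambda^{-m}K^m(a,b)-\psi(a)\psi^*(b)\bigr|\lesssim e^{-\theta m}\omega(a)\omega(b)\qtq{for}m\geq2 .
\end{equation}

Under $\mu_\ell$, the law of $q|_{[0,m]}$ is
\begin{equation}\label{marg}
W_\ell(a_m,a_0)\,\lambda^{-m}\prod_{i=0}^{m-1}d\rho_{a_ia_{i+1}}\prod_{i=0}^mda_i,
\quad W_\ell(b,a):=\frac{\lambda^mK^{\ell-m}(b,a)}{\int K^\ell(a',a')\,da'} .
\end{equation}
We define $\mu_\infty$ by the same formula on every interval with integer endpoints, taking $W_\infty(b,a):=\psi(b)\psi^*(a)$. The eigenvalue equations show that these are consistent probability measures.

By \eqref{gap}, we have $|W_\ell-W_\infty|\lesssim e^{-\theta(\ell-m)}$. Moreover, $\iint\lambda^{-m}K^m\,da\,db\lesssim1$. This proves (i). Each $\mu_\ell$ is invariant under all real translations, so (i) shows that $\mu_\infty$ is as well.

For $m=1$, \eqref{gap} gives $W_\ell(b,a)\lesssim\omega(a)\omega(b)$ uniformly in $\ell$. Thus the first claim in (ii) follows from \eqref{rho}, and \eqref{log} follows by a union bound over unit intervals.

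Lastly, \eqref{marg} shows that $q|_{(-\infty,0]}$ and $q|_{[m,\infty)}$ are conditionally independent given $(a_0,a_m)$, with conditional laws depending only on $a_0$ and $a_m$, respectively. This pair has density $\psi^*(a_0)\lambda^{-m}K^m(a_0,a_m)\psi(a_m)$. So (iii) follows from \eqref{gap}.
\end{proof}

\subsection{Further properties}
Our next result shows that none of the parameters is redundant. It also shows that the Lax operator has spectrum at all negative energies, which are the energies associated with solitons. By contrast, the operators that arise from the Miura map are non-negative.

\begin{corollary}
Distinct choices of $(\beta_{-1},\ldots,\beta_{n-1})$ lead to mutually singular measures $\mu_\infty$. For $\mu_\infty$-almost every $q$, the spectrum of $-\partial^2+q$ is $\R$.
\end{corollary}

\begin{proof}
By Proposition~\ref{P:Gibbs}(iii), the measures are ergodic under translations, so any two are either equal or mutually singular. Suppose that $P$ and $\tilde P$ give the same measure. Comparing the conditional laws on $[0,1]$ given $a_0$ and $a_1$, and using continuity, we see that $\int_0^1(P-\tilde P)(q)\,dx$ depends only on $Jq(0)$ and $Jq(1)$. Hence $\sum(\beta_j-\tilde\beta_j)\frac{\delta E_j}{\delta q}=0$. The summands are homogeneous of different weights, so all coefficients vanish.

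By \eqref{log}, $q$ almost surely grows more slowly than any power, so $-\partial^2+q$ is essentially selfadjoint. Given $c\in\R$ and an integer $m\geq1$, \eqref{marg} shows that the event $\sup_{[0,m]}|q-c|<\frac1m$ has positive probability. By ergodicity, some translate of this event occurs almost surely. Weyl's criterion then shows that the spectrum contains $[c,\infty)$ for every integer $c$.
\end{proof}

We close this section with the negative part of Theorem~\ref{T:1.1}.

\begin{proposition}\label{P:odd}
If $n\geq1$ is odd, then $Z_\ell=\infty$ for all $0<\ell<\infty$.
\end{proposition}

\begin{proof}
The soliton $-2\sech^2x$ is reflectionless and has one eigenvalue. The formula \eqref{ZF}, which is valid for Schwartz functions, shows that it has $E_n<0$. So there is an $f\in C_c^\infty(\R)$ with $E_n(f)<0$. For large $\lambda$, the function $h(x)=\lambda^2f(\lambda x)$ is supported in one period.

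In the integral defining $Z_\ell$, substitute $q=h+y$ and keep only those $y$ whose mean lies in $[0,1]$. These carry a probability measure. The Cameron--Martin formula, Jensen's inequality, and \eqref{pert} give
\[
\log Z_\ell\geq-\tfrac12\|h^{(n)}\|_{L^2}^2-\E\int_{\T_\ell}P(h+y)\,dx
\geq\lambda^{2n+3}\Bigl[-E_n(f)-\eps\int_\R\nu(f)\,dx\Bigr]-C_{\eps,\ell}.
\]
Now fix $\eps$ small and send $\lambda\to\infty$.
\end{proof}

\section{Infinitesimal invariance}\label{S:4}

By a \emph{cylinder function} we mean one of the form
\[
F(q)=\Psi\bigl(\langle q,\varphi_1\rangle,\ldots,\langle q,\varphi_m\rangle\bigr),
\]
where $\Psi\in C^1(\R^m)$ is bounded with bounded gradient. The $\varphi_i$ belong to $C^\infty(\T_\ell)$ when $\ell<\infty$ and to $C_c^\infty(\R)$ when $\ell=\infty$. The derivative of $F$ along \eqref{kdv} is
\[
\mathcal AF(q):=\sum_i\partial_i\Psi\cdot\bigl[\langle q,\varphi_i'''\rangle-3\langle q^2,\varphi_i'\rangle\bigr].
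\]

\begin{proposition}\label{P:Liouville}
For every $\ell\leq\infty$ and every cylinder function $F$, we have $\int\mathcal AF\,d\mu_\ell=0$.
\end{proposition}

We will prove this on the circle by Galerkin approximation. As in \cite{TV,Zh}, the point is that the truncated flow almost conserves $G$. Fix $\ell<\infty$; constants in this section may depend on $\ell$. Let $\Pi_N$ be the projection onto Fourier modes $|k|\leq N$, and set
\[
X(q):=-q'''+3(q^2)'\qtq{and}A(q):=\sup_k\,\langle k\rangle^{n-\frac14}|\hat q(k)| .
\]

\begin{lemma}\label{L:almost}
If $q=\Pi_Nq$, then $R_N(q):=dG|_q\bigl(\Pi_NX(q)\bigr)$ satisfies
\[
|R_N(q)|\lesssim N^{-\frac12}\bigl(1+A(q)\bigr)^{n+3}.
\]
\end{lemma}

\begin{proof}
As $G$ is conserved by \eqref{kdv}, we have $dG|_q(X(q))=0$. Thus
\[
R_N(q)=-3\bigl\langle\tfrac{\delta G}{\delta q},(1-\Pi_N)(q^2)'\bigr\rangle .
\]
The constant and linear terms of $\frac{\delta G}{\delta q}$ have no modes beyond $N$, so they do not contribute. Each remaining monomial has $r$ factors, with $2\leq r\leq n+1$, and at most $2n-2$ derivatives. Writing $|\hat q|^{*r}$ for the $r$-fold convolution, we deduce that
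\[
|R_N(q)|\lesssim N^{2n-1}\sum_{r=2}^{n+1}\ \sum_{|k|>N}|\hat q|^{*r}(k)\,|\hat q|^{*2}(k).
\]
Suppose $k=k_1+\cdots+k_r$ with all $|k_i|\leq N<|k|$. Then one of the $k_i$ has size at least $N/r$, and another has size at least $(|k|-N)/r$. Bounding the first factor pointwise and summing over the others gives
\[
|\hat q|^{*r}(k)\lesssim A(q)^r\,N^{-n+\frac14}\,(|k|-N)^{-n+\frac54}.
\]
As $n\geq2$, the last factor is square summable over $|k|>N$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Liouville}]
Suppose first that $\ell<\infty$. Let $\chi\in C_c^\infty(\R)$ equal one near the origin, and set $\chi_B(q):=\chi(\|q\|_{L^2}^2/B)$. On the range of $\Pi_N$, the vector field $\Pi_NX$ is divergence free and conserves the $L^2$ norm. Moreover, the image of $\gamma_\ell$ under $\Pi_N$ has Lebesgue density proportional to $\exp\{-\frac12\|q^{(n)}\|_{L^2}^2\}$. Integrating by parts in finite dimensions therefore gives
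\begin{equation}\label{IBP}
\int\bigl[dF(\Pi_NX)-F\,R_N\bigr](\Pi_Nq)\;D_N(q)\,d\gamma_\ell(q)=0,
\end{equation}
where
\[
D_N(q):=\chi_B(\Pi_Nq)\,e^{-\int P(\Pi_Nq)\,dx}.
\]

We claim that $D_N$ is bounded in $L^2(\gamma_\ell)$ uniformly in $N$. Choose $s<n-\frac12$ close to $n-\frac12$. Consider a monomial of $P$ with $d\geq2$ factors and $m$ derivatives. By H\"older's inequality, the embedding $H^{1/2-1/d}\hookrightarrow L^d$, and interpolation, its integral is
\[
O_B\bigl(\|q\|_{H^s}^{(m+d/2-1)/s}\bigr)\qtq{whenever}\|q\|_{L^2}^2\lesssim B .
\]
Now $m\leq2n-2$ if $d=2$, and $m\leq2n+4-2d$ if $d\geq3$. In both cases, $m+\frac d2-1\leq2n-\frac32<2s$. On the support of $D_N$, the mean of $q$ is also confined to a bounded interval. Thus the claim follows from Fernique's theorem. The same estimates show that $\int P$ is continuous on $H^s$, so $D_N\to\chi_Be^{-\int P}$ almost everywhere and in $L^1(\gamma_\ell)$.

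On the set where the mean is bounded, $A(q)$ has moments of all orders. So by Lemma~\ref{L:almost}, the term in \eqref{IBP} involving $R_N$ tends to zero. On the support of $D_N$, the first term in brackets is bounded uniformly in $N$, and it converges pointwise to $\mathcal AF(q)$. Hence $\int\chi_B\,\mathcal AF\,d\mu_\ell=0$. We now send $B\to\infty$, using \eqref{log}.

Lastly, a cylinder function on the line is also one on every sufficiently long circle. The case $\ell=\infty$ thus follows from Proposition~\ref{P:Gibbs}(i), with \eqref{log} providing uniform integrability.
\end{proof}

\section{Dynamics and invariance for KdV in infinite volume}\label{S:5}

Samples of $\mu_\infty$ are unbounded, so we must specify the class in which solutions are sought. The growth condition below does not refer to any particular ensemble.

\begin{definition}[Tempered solution]
A continuous map $q:[-T,T]\to C^1(\R)$ is a \emph{tempered solution} if it solves \eqref{kdv} in the sense of distributions and
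\[
\Lambda_T(q):=\sup_{R\geq2}\ \frac1{\log^2R}\int_{-T}^T\|q(t)\|_{C^{5/4}([-R,R])}^3\,dt<\infty .
\]
A global solution is tempered if this holds for every $T>0$.
\end{definition}

\begin{theorem}[Dynamics of the generalized Gibbs ensembles]\label{T:flow}
There is a Borel set $\mathcal G\subset C^1(\R)$ and a group $\Phi(t)$ of Borel bijections of $\mathcal G$ so that for each $q^0\in\mathcal G$, the orbit $\Phi(t)q^0$ is the only tempered solution with initial data $q^0$. For every ensemble of even order $n\geq2$, the following hold:\\
\textup{(a)} For each $\ell\leq\infty$, we have $\mu_\ell(\mathcal G)=1$, and $\Phi(t)$ preserves $\mu_\ell$.\\
\textup{(b)} For each non-integer $0<s<n-\frac12$, there is a $\sigma>0$ so that
\[
\sup_{\ell\leq\infty}\int\bigl\|\Phi(t)q^0\bigr\|_{C^\sigma_t([-T,T];C^s(I))}^r\,d\mu_\ell(q^0)<\infty
\]
for all $T>0$, all $1\leq r<\infty$, and all compact intervals $I$.\\
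\textup{(c)} Suppose $q^0_\ell$ have laws $\mu_\ell$ and converge to $q_\infty^0$ locally uniformly, in probability. Then $\Phi(t)q^0_\ell\to\Phi(t)q^0_\infty$ in probability in $C([-T,T];C^s(I))$, for all $s$, $T$, and $I$ as above.
\end{theorem}

Couplings as in (c) exist by Proposition~\ref{P:Gibbs}(i). We prove the theorem at the end of the section, after treating uniqueness and existence in turn.

\begin{lemma}[Stability]\label{L:stab}
Let $q$ and $\tilde q$ be tempered solutions on $[-T,T]$, and let $w=q-\tilde q$. For integers $R\geq2$, set
\[
y_R(t):=\int_\R\sech\bigl(\tfrac xR\bigr)\,w(t,x)^2\,dx .
\]
Then there is a $C$, depending only on $T$ and on an upper bound for $\Lambda_T(q)+\Lambda_T(\tilde q)$, so that
\begin{equation}\label{stab}
\sup_{|t|\leq T}y_R(t)\leq\exp\bigl\{C\log^{2/3}R\bigr\}\bigl[y_R(0)+R^{-1/5}\bigr].
\end{equation}
In particular, tempered solutions are determined by their initial data.
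\end{lemma}

\begin{proof}
We may assume $y_R(0)<\infty$. Write $\phi(x)=\sech(x/R)$ and $u=q+\tilde q$, and let
\[
M_R(t):=1+\|q(t)\|_{C^{5/4}([-R,R])}+\|\tilde q(t)\|_{C^{5/4}([-R,R])}.
\]
The difference solves $w_t=-w'''+3(uw)'$. Hence
\begin{equation}\label{energy}
y_R(t)-y_R(0)=\int_0^t\!\!\int_\R-3\phi'(w')^2+\bigl[\phi'''+3\phi u'-3\phi'u\bigr]w^2\,dx\,dt' .
\end{equation}
For compactly supported weights, this identity is justified by mollifying in $x$, since the solutions are continuous in $C^1(\R)$. It extends to $\phi$ by dominated convergence, since they are tempered.

We will use that $|\phi^{(j)}|\lesssim R^{-j}\phi$ and that $\phi$ is comparable to a constant on each unit interval. The region $|x|\geq R^2$ contributes to \eqref{energy} at most a multiple of
\[
\sum_{j\geq0}2^jR^2e^{-2^jR}\int_{-T}^TM_{2^{j+1}R^2}(t)^3\,dt\leq CR^{-1}.
\]
In the region $|x|\leq R^2$, the terms involving $w^2$ contribute $O(M_{R^2}y_R)$ at each time.

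It remains to treat the term involving $w'$. On any unit interval $I$ and for any $N\geq1$, subdividing into intervals of length comparable to $1/N$ shows that
\[
\int_I(w')^2\,dx\lesssim N^2\int_Iw^2\,dx+N^{-\frac12}\|w\|_{C^{5/4}(I)}^2 .
\]
Taking $N=R^{1/2}$ and using $\int\phi\lesssim R$, we obtain
\[
\int_{|x|\leq R^2}|\phi'|(w')^2\,dx\lesssim y_R+R^{-\frac14}M_{R^2}^2 .
\]
Altogether,
\[
y_R(t)\leq y_R(0)+CR^{-\frac15}+C\Bigl|\int_0^tM_{R^2}(t')\,y_R(t')\,dt'\Bigr| .
\]
By H\"older's inequality, $\int_{-T}^TM_{R^2}\,dt\leq C\log^{2/3}R$. So \eqref{stab} follows from Gronwall's inequality. If $w(0)=0$, then the right-hand side of \eqref{stab} tends to zero as $R\to\infty$, which proves uniqueness.
\end{proof}

For existence, we use the stationary case of the superposition principle of Ambrosio and Trevisan \cite[Theorem~7.1]{AT}. It reads as follows. Let $\mathfrak m$ be a probability measure on $\R^\infty$, and let $c=(c_i)$ be a Borel vector field with each $c_i\in L^1(\mathfrak m)$. Suppose that $\int\sum c_i\,\partial_i\Psi\,d\mathfrak m=0$ for every $\Psi\in C^1_b$ that depends on finitely many coordinates. Then on any compact time interval there is a random curve $z(t)$ that has law $\mathfrak m$ at every time and whose coordinates are absolutely continuous, with $\dot z_i=c_i(z)$.

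\begin{lemma}\label{L:exist}
For each $\ell\leq\infty$ and $T>0$, there is a random tempered solution $q$ on $[-T,T]$ that has law $\mu_\ell$ at every time. It obeys the bounds in Theorem~\textup{\ref{T:flow}(b)}, and $\E\,\Lambda_T(q)\lesssim T$ uniformly in $\ell$.
\end{lemma}

\begin{proof}
Choose a countable dense family of test functions $\varphi_i$, in $C^\infty(\T_\ell)$ or in $C_c^\infty(\R)$ as appropriate. The map $q\mapsto(\langle q,\varphi_i\rangle)_i$ is a continuous injection of $C^1(\T_\ell)$, respectively $C^1(\R)$, into $\R^\infty$. So it is a Borel isomorphism onto its image. Let $\mathfrak m$ be the image of $\mu_\ell$. Put
\[
c_i=\langle q,\varphi_i'''\rangle-3\langle q^2,\varphi_i'\rangle
\]
on the image and $c_i=0$ elsewhere. By \eqref{log} and Proposition~\ref{P:Liouville}, the superposition principle applies. It provides a measurable process $q(t)$ with law $\mu_\ell$ at each time, such that for all $t_1<t_2$, almost surely,
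\begin{equation}\label{integrated}
q(t_2)-q(t_1)=-\partial_x^3\int_{t_1}^{t_2}q\,dt+3\partial_x\int_{t_1}^{t_2}q^2\,dt
\end{equation}
in the sense of distributions.

Given $s$, choose $s'$ with $\max\{s,n-1\}<s'<n-\frac12$. We mollify $q(t_2)-q(t_1)$ in $x$ at scale $\eps\leq1$. The mollified function is estimated using \eqref{integrated}, and the remainder using the $C^{s'}$ norms of $q(t_1)$ and $q(t_2)$. By \eqref{log} and Minkowski's inequality, this gives
\[
\bigl(\E\|q(t_2)-q(t_1)\|_{C^s(I)}^r\bigr)^{1/r}\lesssim_{r,I}\eps^{-s-3}|t_2-t_1|+\eps^{s'-s},
\]
uniformly in $\ell$. Optimizing in $\eps$ gives a positive power of $|t_2-t_1|$ that does not depend on $r$. Kolmogorov's continuity theorem now yields a version of $q$ with the bounds in Theorem~\ref{T:flow}(b). Taking $s>1$ shows that this version is continuous in $C^1(\R)$, and so it satisfies \eqref{integrated} for all times simultaneously.

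Finally, let $R_j=\exp(2^j)$. As $\log R_{j+1}=2\log R_j$, it follows from \eqref{log} that
\[
\E\,\Lambda_T(q)\lesssim\sum_{j\geq0}4^{-j}\,\E\int_{-T}^T\|q(t)\|_{C^{5/4}([-R_j,R_j])}^3\,dt\lesssim T\sum_{j\geq0}2^{-j/2}\lesssim T .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flow}]
The global tempered solutions form a Borel subset of the Polish space $C(\R;C^1(\R))$, and this subset is invariant under time translation. By Lemma~\ref{L:stab}, the continuous map $q\mapsto q(0)$ is injective on it. Let $\mathcal G$ be the image. By the Lusin--Souslin theorem, $\mathcal G$ is Borel and the inverse map is Borel. This defines $\Phi(t)$, and uniqueness gives the group property.

By Lemma~\ref{L:exist}, $\mu_\ell$-almost every $q^0$ admits a tempered solution on $[-T,T]$ for every integer $T$. By uniqueness, these fit together into a global solution, so $\mu_\ell(\mathcal G)=1$. Uniqueness also shows that the process in Lemma~\ref{L:exist} is almost surely equal to $\Phi(t)q(0)$. This proves (a) and (b).

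For (c), we apply Lemma~\ref{L:stab} to $\Phi(t)q^0_\ell$ and $\Phi(t)q^0_\infty$. By Lemma~\ref{L:exist}, the constant $C$ in \eqref{stab} is bounded in probability, uniformly in $\ell$. For fixed $R$, our hypothesis and \eqref{log} show that $y_R(0)\to0$ in probability. Sending first $\ell\to\infty$ and then $R\to\infty$, we obtain convergence in probability in $C([-T,T];L^2(I))$. Interpolating with (b) completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}. Anal. PDE \textbf{7} (2014).

\bibitem{AFS} Z. Ammari, S. Farhat, and V. Sohinger, \emph{Almost sure existence of global solutions for general initial value problems}. Preprint (2023).

\bibitem{BG} N. Barashkov and M. Gubinelli, \emph{A variational method for $\Phi^4_3$}. Duke Math. J. \textbf{169} (2020).

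\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein, and M. Luki\'c, \emph{Almost periodicity in time of solutions of the KdV equation}. Duke Math. J. \textbf{167} (2018).

\bibitem{B94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}. Comm. Math. Phys. \textbf{166} (1994).

\bibitem{B00} J. Bourgain, \emph{Invariant measures for NLS in infinite volume}. Comm. Math. Phys. \textbf{210} (2000).

\bibitem{BS} B. Bringmann and G. Staffilani, \emph{Invariant Gibbs measures for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume}. arXiv:2505.22478.

\bibitem{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}. Comm. Pure Appl. Math. \textbf{32} (1979).

\bibitem{FU} D. Feyel and A. S. \"Ust\"unel, \emph{Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space}. Probab. Theory Related Fields \textbf{128} (2004).

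\bibitem{FKV} J. Forlano, R. Killip, and M. Vi\c{s}an, \emph{Invariant measures for mKdV and KdV in infinite volume}. Preprint (2024).

\bibitem{GHS} F. Gesztesy, H. Holden, and B. Simon, \emph{Absolute summability of the trace relation for certain Schr\"odinger operators}. Comm. Math. Phys. \textbf{168} (1995).

\bibitem{GM} A. Guionnet and R. Memin, \emph{Large deviations for Gibbs ensembles of the classical Toda chain}. Electron. J. Probab. \textbf{27} (2022).

\bibitem{HLT} D. Hundertmark, E. H. Lieb, and L. E. Thomas, \emph{A sharp bound for an eigenvalue moment of the one-dimensional Schr\"odinger operator}. Adv. Theor. Math. Phys. \textbf{2} (1998).

\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c{s}an, \emph{Invariance of white noise for KdV on the line}. Invent. Math. \textbf{222} (2020).

\bibitem{KXZ} S. Kotani, J. Xu, and S. Zhang, \emph{Toda flow with unbounded initial data}. arXiv:2604.05434.

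\bibitem{KMGZ} M. D. Kruskal, R. M. Miura, C. S. Gardner, and N. J. Zabusky, \emph{Korteweg--de Vries equation and generalizations. V. Uniqueness and nonexistence of polynomial conservation laws}. J. Math. Phys. \textbf{11} (1970).

\bibitem{LRS} J. L. Lebowitz, H. A. Rose, and E. R. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}. J. Stat. Phys. \textbf{50} (1988).

\bibitem{LPSV} Z. Lee, N. Pavlovi\'c, G. Staffilani, and N. Visciglia, \emph{Low-regularity invariant measure for the complex-valued mKdV}. arXiv:2603.18310.

\bibitem{MV} H. P. McKean and K. L. Vaninsky, \emph{Statistical mechanics of nonlinear wave equations}. In: Trends and perspectives in applied mathematics, Springer, 1994.

\bibitem{QV} J. Quastel and B. Valk\'o, \emph{KdV preserves white noise}. Comm. Math. Phys. \textbf{277} (2008).

\bibitem{Rider} B. Rider, \emph{On the $\infty$-volume limit of the focusing cubic Schr\"odinger equation}. Comm. Pure Appl. Math. \textbf{55} (2002).

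\bibitem{Schaefer} H. H. Schaefer, \emph{Banach lattices and positive operators}. Springer, 1974.

\bibitem{Spohn} H. Spohn, \emph{Hydrodynamic scales of integrable many-body systems}. World Scientific, 2024.

\bibitem{Tal} M. Talagrand, \emph{Transportation cost for Gaussian and other product measures}. Geom. Funct. Anal. \textbf{6} (1996).

\bibitem{TW} L. Tolomeo and H. Weber, \emph{Phase transition for invariant measures of the focusing Schr\"odinger equation}. arXiv:2306.07697.

\bibitem{TV} N. Tzvetkov and N. Visciglia, \emph{Invariant measures and long-time behavior for the Benjamin--Ono equation}. Int. Math. Res. Not. (2014).

\bibitem{Willems} J. C. Willems, \emph{Dissipative dynamical systems. I. General theory}. Arch. Rational Mech. Anal. \textbf{45} (1972).

\bibitem{ZF} V. E. Zakharov and L. D. Faddeev, \emph{Korteweg--de Vries equation: a completely integrable Hamiltonian system}. Funct. Anal. Appl. \textbf{5} (1971).

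\bibitem{Zh} P. E. Zhidkov, \emph{Korteweg--de Vries and nonlinear Schr\"odinger equations: qualitative theory}. Lecture Notes in Math. \textbf{1756}, Springer, 2001.

\end{thebibliography}

\end{document}
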